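\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\bH}{\mathbf H}
\newcommand{\kk}{\mathsf k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

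\title[Computing totally geodesic submanifolds]{Computing and bounding the totally geodesic submanifolds of a hyperbolic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a non-arithmetic hyperbolic manifold of finite volume and dimension $n\ge3$, we show that the finite list of its maximal totally geodesic submanifolds can be computed. Submanifolds that have not yet been found give rise to points of an effectively closed (i.e., $\Pi^0_1$) subset of a computably compact space, and the search stops when this set is seen to be empty. It follows that it is decidable whether a hyperbolic $3$-manifold contains an immersed totally geodesic surface. Using the Chabauty space, we then bound the number and the volumes of the maximal submanifolds in terms of the volume of the ambient manifold. The bound is computable for $n\ge4$. For $n=3$ it holds uniformly over the infinitely many non-arithmetic manifolds of bounded volume.
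\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finiteness theorem proved by compactness need not tell us how to find the finitely many objects. This paper deals with such a theorem in hyperbolic geometry.

Let $M$ be an orientable hyperbolic manifold or orbifold of finite volume and dimension $n\ge3$. A \emph{geodesic submanifold} of $M$ is the image of a complete totally geodesic immersion of finite volume and of dimension between $2$ and $n-1$. It is \emph{maximal} if it lies in no larger one. Answering a question of Reid and McMullen, Bader, Fisher, Miller and Stover \cite{BFMS} proved that a non-arithmetic $M$ has only finitely many maximal geodesic submanifolds. Margulis and Mohammadi \cite{MM} proved this independently for closed $3$-manifolds, and hybrid manifolds had been treated in \cite{FLMS}.

The general proofs derive a contradiction from an infinite sequence of submanifolds, so they give neither a list nor a bound. More is known in special cases. Lindenstrauss and Mohammadi \cite{LM} bound the number of geodesic surfaces in hybrid $3$-manifolds. Le and Palmer \cite{LP} determine the surfaces in infinitely many twist knot complements. Basilio, Lee and Malionek \cite{BLM} give an algorithm for \emph{embedded} surfaces in $3$-manifolds. Baldi and Urbanik \cite{BU} solve related algorithmic problems for variations of Hodge structure, by methods that rely on complex algebraic geometry. As far as we know, both the algorithmic problem and the problem of a bound in terms of volume have remained open for general real hyperbolic manifolds.

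Our starting point is an idea of Melnikov and Nies \cite{MN}. They compactify a computably locally compact group effectively, and exhibit its Chabauty space of closed subgroups as a $\Pi^0_1$ subset of a computably compact space. A property that quantifies over all closed subgroups can then have low arithmetical complexity. We apply this idea first to invariant measures, and then to the Chabauty space itself.

We now describe the three results. Precise definitions are in Section~\ref{s:prelim}.

\subsection{Computing the submanifolds}
Let $G=\SO_0(n,1)$. By rigidity, each lattice in $G$ is conjugate to one whose matrices have algebraic entries. A finite generating set of such a lattice is a legitimate input for an algorithm.

\begin{theorem}\label{thm:main}
There is an algorithm that, given $n\ge3$ and generators with algebraic entries of a non-arithmetic lattice $\Gamma\le G$, lists the maximal geodesic submanifolds of $\Gamma\bs\HH^n$ without repetition and then halts.
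\end{theorem}

Each submanifold is returned as a subspace of $\HH^n$ with an algebraic basis. A blind search eventually finds every one of them; the difficulty is to know when to stop. We attach to each finite list a $\Pi^0_1$ class of measures, which is non-empty if something is missing from the list. The superrigidity theorem of \cite{BFMS} implies that these classes are eventually empty, and emptiness is a $\Sigma^0_1$ event. We obtain no estimate of the running time.

\subsection{The case of $3$-manifolds}
In dimension three the input can be purely topological, and no arithmetic hypothesis is needed.

\begin{theorem}\label{thm:three}
Given a triangulation of a compact orientable $3$-manifold whose interior $M$ is hyperbolic of finite volume, one can compute the number of geodesic surfaces in $M$, as an element of $\mathbb N\cup\{\infty\}$. In particular, it is decidable whether $M$ contains an immersed totally geodesic surface of finite area.
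\end{theorem}

\subsection{An application to bounds in terms of volume}

\begin{theorem}\label{thm:vol}
For each $n\ge3$ there is a function $f_n\colon\mathbb N\to\mathbb N$ with the following property. In a non-arithmetic hyperbolic $n$-manifold of volume at most $b$, the number of maximal geodesic submanifolds and the volume of each of them are at most $f_n(b)$. More precisely:
\begin{enumerate}
\item for $n\ge4$ there is a computable such function, valid also for orbifolds;
\item for $n=3$ the total area of all geodesic surfaces is bounded in terms of $b$.
\end{enumerate}
\end{theorem}

For $n\ge4$ there are only finitely many manifolds of volume at most $b$ \cite{Wa}, so the content of (1) is computability. For $n=3$ Dehn filling produces infinitely many, and the content of (2) is that a bound exists at all. Its proof combines limits in the Chabauty space with a height argument, and with superrigidity over valued fields that need not be locally compact.

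\section{Computable compactness, lattices, and rigidity}\label{s:prelim}

\subsection{Computable compactness}
We use the terminology of \cite{DM,MN}. A computable metric space is \emph{computably compact} if one can compute, for each $j$, a finite cover by basic balls of radius $2^{-j}$. A subset is $\Pi^0_1$ if its complement is a c.e.\ union of basic open balls. The following statements hold uniformly; see \cite{DM} for the first two and \cite{HR,GHR} for the third.

\begin{fact}\label{f:cc}
Let $K$ be computably compact.
\begin{enumerate}
\item From a c.e.\ open cover of a $\Pi^0_1$ subset of $K$ one can compute a finite subcover. In particular, emptiness of a $\Pi^0_1$ subset is a $\Sigma^0_1$ property.
\item A computable image of $K$ is computably compact, and hence $\Pi^0_1$.
\item The space $\Prob(K)$ of Borel probability measures is computably compact. The measures invariant under a computable map form a $\Pi^0_1$ subset. So do the measures with $\nu(C)\ge c$, for $C$ a $\Pi^0_1$ set and $c$ rational.
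\end{enumerate}
\end{fact}

Let $G^*$ be the $1$-point compactification of $G$, let $\mathcal K(G^*)$ be its hyperspace of closed sets, and let $\mathcal S(G)$ be the Chabauty space.

\begin{theorem}[\cite{MN}]\label{t:MN}
The space $\mathcal K(G^*)$ is computably compact, and $\Lambda\mapsto\Lambda\cup\{\infty\}$ identifies $\mathcal S(G)$ with a $\Pi^0_1$ subset of it.
\end{theorem}

In this presentation, meeting a c.e.\ open subset of $G$ and missing a computably compact subset of $G$ are both c.e.\ open conditions.

\subsection{Lattices}
Let $\la x,y\ra=-x_0y_0+x_1y_1+\dots+x_ny_n$, with standard basis $e_0,\dots,e_n$. We use the hyperboloid model of $\HH^n$, with base point $o=e_0$. The Euclidean operator norm of $g\in G$ is $\|g\|=\|g^{-1}\|=e^{d(o,go)}$. Put
\[G[r]=\{g\in G:\|g\|\le r\},\qquad \HH[r]=G[r]\,o .\]
Let $P_0$ be the plane in $\HH^n$ spanned by $e_0,e_1,e_2$, and let $W=\SO_0(2,1)$ act on these three coordinates. For a lattice $\Gamma$, the group $W$ acts on the right on $X=\Gamma\bs G$.

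First-order statements about the reals with algebraic parameters are decidable, by Tarski's theorem. We use this without further mention. It implies that compact semialgebraic sets with such parameters are computably compact.

\begin{definition}
A \emph{$\Gamma$-subspace} is a totally geodesic subspace $Q\subset\HH^n$, with $2\le\dim Q\le n-1$, whose stabiliser $\Gamma_Q$ has finite covolume on $Q$. Put
\[Y_Q=\{\Gamma g\in X: gP_0\subseteq\gamma Q\text{ for some }\gamma\in\Gamma\}.\]
For a finite set $L$ of $\Gamma$-subspaces, put $Y_L=\bigcup_{Q\in L}Y_Q$.
\end{definition}

Geodesic submanifolds correspond to $\Gamma$-orbits of $\Gamma$-subspaces. A $\Gamma$-subspace is spanned by null eigenvectors of loxodromic elements of $\Gamma$. So there are only countably many, and they have algebraic bases if $\Gamma$ has algebraic entries.

\begin{fact}[Poincar\'e algorithm; see \cite{Ri,EP}]\label{f:poin}
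There is a procedure that, given finitely many isometries of $\HH^m$ with algebraic entries, $m\ge2$, halts if and only if they generate a lattice. It then returns a finite-sided Dirichlet polyhedron with algebraic centre, its side pairings, and a presentation of the lattice.
\end{fact}

The procedure tries all algebraic centres and all finite sets of group elements. It tests for finite volume and for the hypotheses of Poincar\'e's theorem, and searches for expressions of the generators in the side pairings. We also recall two properties of the polyhedron \cite[Chapter~12]{Rc}. Each ideal vertex is fixed by a non-trivial unipotent element of the lattice. Removing a horoball at each ideal vertex leaves a bounded set.

\subsection{Measure rigidity and superrigidity}
The next fact is a standard consequence of Ratner's theorem \cite{Rt}; we verify it in Appendix~\ref{A}.

\begin{fact}\label{f:ratner}
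If a $W$-invariant probability measure on $X$ vanishes on $Y_Q$ for every $\Gamma$-subspace $Q$, then it is the Haar measure.
\end{fact}

Suppose that $\Gamma$ acts on a standard Borel space $Z$. Let $\Gamma$ act diagonally on $G\times Z$, and let $W$ act on the first factor on the right.

\begin{definition}
A \emph{lift with fibre $Z$} is a $W$-invariant probability measure on $\Gamma\bs(G\times Z)$ that projects to the Haar measure on $X$.
\end{definition}

By disintegration, a lift is the same as a measurable map $g\mapsto\nu_g\in\Prob(Z)$ with $\nu_{\gamma gw}=\gamma\nu_g$ almost everywhere. Equivariant Borel maps push lifts forward.

Let $\bH$ be the quotient of the algebraic group $\SO(n,1)$ by its centre. It acts by conjugation on the space $V$ of traceless operators that are self-adjoint for $\la\,,\ra$. This representation is defined over $\QQ$, and is faithful and absolutely irreducible.

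\begin{theorem}[\cite{BFMS}]\label{t:BFMS}
Let $\Gamma\le G$ be a lattice, and let $\kk$ be $\CC$ or a finite extension of $\QQ_p$. Let $\rho\colon\Gamma\to\bH(\kk)$ have unbounded, Zariski dense image. If there is a lift with fibre $\PP(V_\kk)$, then $\rho$ extends to a continuous homomorphism $G\to\bH(\kk)$.
\end{theorem}

This is \cite[Theorem~1.6]{BFMS}; the compatibility hypothesis there is verified for these targets in Section~3 of that paper. We will use the conclusion in the form
\begin{equation}\label{e:ext}
\kk=\CC,\ \text{ and $\Ad\circ\rho$ is equivalent to $\Ad|_\Gamma$ over $\CC$.}
\end{equation}
Indeed, $\kk=\CC$ because $G$ is connected. The complexified derivative of the extension has image normalised by $\rho(\Gamma)$, so this image is an ideal. It is not a proper ideal, since $\rho(G)$ is Zariski dense. So the complexified derivative is an isomorphism, and it intertwines the two representations.

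\section{Effective tightness of invariant measures}\label{s:tight}

The aim of this section is Proposition~\ref{p:tight}. It says, with computable constants, that an invariant measure cannot concentrate in the cusps or next to a submanifold that it does not charge. Qualitative statements of this kind are due to Dani and Margulis \cite{DaM}; see also \cite{MS}. Our proof is a drift argument in the style of Eskin and Margulis \cite{EM}. In this section and the next, $\Gamma$ is a lattice given by generators with algebraic entries, and all procedures are uniform in $\Gamma$.

\subsection{Computing with a lattice}

\begin{lemma}\label{l:comp}
\begin{enumerate}
\item Given $r$, one can list $\Gamma\cap G[r]$.
\item The set of $\Gamma$-subspaces is c.e.
\item Given a $\Gamma$-subspace $Q$ and $r$, one can compute the finite list of translates of $Q$ that meet $\HH[r]$.
\item One can compute a Dirichlet polyhedron $D$, and null vectors $\xi_1,\dots,\xi_l$ representing its ideal vertices, such that for each $i$ the horoballs $\{x:\la x,\xi\ra^2<1\}$, $\xi\in\Gamma\xi_i$, are pairwise disjoint.
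\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ be the centre of $D$. For each $\gamma\ne1$ there is a side pairing $s$ with $d(p,s\gamma p)<d(p,\gamma p)$. So the finitely many elements that move $p$ at most a given distance are obtained from $1$ by repeated multiplication by side pairings, without ever exceeding that distance.

(2) Run through the subspaces $Q$ with algebraic bases and the finite subsets of $\Gamma_Q$, and apply Fact~\ref{f:poin} to the restrictions to $Q$. This finds all $\Gamma$-subspaces, because lattices are finitely generated. It also provides a finite-sided polyhedron $D_Q\subseteq Q$ of finite volume with $\Gamma_QD_Q=Q$.

(3) By (1) we can compute $\epsilon>0$ such that each element of $\Gamma$ without fixed points in $\HH^n$ moves every point of $\Gamma\HH[r]$ by at least $\epsilon$. For each ideal vertex of $D_Q$, find an element of $\Gamma_Q$ that fixes it and restricts to a non-trivial unipotent on $Q$. This element has no fixed point in $\HH^n$, and it moves the points of some horoball of $Q$ by less than $\epsilon$. So we can compute $R$ with $D_Q\cap\Gamma\HH[r]\subseteq\HH[R]$. A translate of $Q$ that meets $\HH[r]$ can be written as $\gamma Q$, where $\gamma y\in\HH[r]$ for some $y\in D_Q$. Then $y\in\HH[R]$, so $\gamma\in G[rR]$. Now use (1).

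(4) This is a form of Shimizu's lemma; see Appendix~\ref{B}.
\end{proof}

\subsection{A drift estimate}
For a positive semidefinite quadratic form $q$ on $\RR^{n+1}$, put
\[\phi_q(g)=q(ge_0)+q(ge_1)+q(ge_2).\]
Let $a_t\in W$ be the translation by $t\ge0$ in the coordinates $e_0,e_1$. Let $\kappa_\theta\in W$ be the rotation by $\theta$ in the coordinates $e_1,e_2$. Probabilities refer to a uniformly distributed angle $\theta$.

\begin{lemma}\label{l:one}
We have $e^{-2t}\phi_q(g)\le\phi_q(g\kappa_\theta a_t)\le e^{2t}\phi_q(g)$. With probability at least $1-8e^{-t/4}$ we have $\phi_q(g\kappa_\theta a_t)\ge e^t\phi_q(g)$.
\end{lemma}

\begin{proof}
The number $\phi_q(gw)$ is the squared Hilbert--Schmidt norm of $Aw$, for a linear map $A$ on $\RR^3$ that depends only on $q$ and $g$. This gives the first assertion. Evaluating $A\kappa_\theta a_t$ at the unit vector $(e_0+e_1)/\sqrt2$ gives
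\[\phi_q(g\kappa_\theta a_t)\ge\tfrac12e^{2t}p(\theta),\quad\text{where }p(\theta)=q\big(g(e_0+\cos\theta\,e_1+\sin\theta\,e_2)\big).\]
The mean of $p$ is at least $\phi_q(g)/2$. Moreover, $p(\theta)=|c|\prod_j|e^{i\theta}-z_j|$ with at most four factors.

Put $\eta=2e^{-t/4}$; we may assume $\eta<1$. If $\alpha$ is the angle between $e^{i\theta}$ and $z_j$, then $|e^{i\theta}-z_j|\ge(1+|z_j|)\sin(\alpha/2)$. So $|e^{i\theta}-z_j|<\eta(1+|z_j|)$ has probability at most $\eta$. Hence $p(\theta)\ge\eta^4\max p\ge8e^{-t}\phi_q(g)$ with probability at least $1-4\eta$.
\end{proof}

For a countable $\Gamma$-invariant set $\mathcal Q$ of such forms, define a function on $X$ by
\[\Phi_{\mathcal Q}(\Gamma g)=\min\{1,\inf\nolimits_{q\in\mathcal Q}\phi_q(g)\}.\]

\begin{lemma}\label{l:drift}
Given integers $N,J\ge1$, one can compute a rational $\epsilon\in(0,1)$ with the following property. Let $K\subseteq X$ be a Borel set such that, whenever $\Gamma g\in K$, at most $N$ forms $q\in\mathcal Q$ have $\phi_q(g)<1$. If $\mu$ is a $W$-invariant probability measure with $\mu\{\Phi_{\mathcal Q}=0\}=0$, then
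\[\mu\{\Phi_{\mathcal Q}<\epsilon\}\le4/J+5\mu(X\setminus K).\]
\end{lemma}

\begin{proof}
Choose an integer $t$ with $e^{t/4}\ge48N$, and choose $\epsilon\le e^{-(4J+2)t}$. Write $w_\theta=\kappa_\theta a_t$ and $h=-\log\Phi_{\mathcal Q}$. Then $h$ is finite almost everywhere, and $|h(xw_\theta)-h(x)|\le2t$.

Let $x=\Gamma g\in K$ with $3t<h(x)<\infty$. A form with $\phi_q(g)\ge1$ satisfies $\phi_q(gw_\theta)\ge e^{-2t}>e^t\Phi_{\mathcal Q}(x)$. There are at most $N$ other forms. By Lemma~\ref{l:one}, with probability at least $5/6$ all of them satisfy $\phi_q(gw_\theta)\ge e^t\Phi_{\mathcal Q}(x)$. So the mean of $h(xw_\theta)-h(x)$ over $\theta$ is at most $-\frac56t+\frac16\cdot2t=-t/2$.

For $T\ge4t$ put $f=\max(h-T,0)$. We have
\[\int\big(f(xw_\theta)-f(x)\big)\,d\mu(x)=0 .\]
Indeed, this holds for the bounded truncations of $f$, and their differences are dominated by $2t$. The integrand vanishes where $h\le T-2t$, and it equals $h(xw_\theta)-h(x)$ where $h>T+2t$. Averaging over $\theta$ gives
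\[\tfrac t2\,\mu(K\cap\{h>T+2t\})\le2t\,\mu\{T-2t<h\le T+2t\}+2t\,\mu(X\setminus K).\]
The intervals $(T-2t,T+2t]$ for $T=4t,8t,\dots,4Jt$ are disjoint. So for one of these $T$ we have $\mu\{T-2t<h\le T+2t\}\le1/J$, and then $\mu\{h>T+2t\}\le4/J+5\mu(X\setminus K)$.
\end{proof}

\subsection{Computable compact sets of large measure}

\begin{proposition}\label{p:tight}
Given a finite set $L$ of $\Gamma$-subspaces and a rational $\delta\in(0,1)$, one can compute a compact semialgebraic set $C(L,\delta)\subseteq G$ whose image $C'$ in $X$ satisfies:
\begin{enumerate}
\item $C'\cap Y_L=\emptyset$;
\item $\mu(C')\ge1-\delta$ for every $W$-invariant probability measure $\mu$ with $\mu(Y_L)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $J$ with $4/J\le\delta/12$. We apply Lemma~\ref{l:drift} twice.

First let $\mathcal Q$ consist of the forms $q=\la\cdot,\xi\ra^2$ with $\xi\in\bigcup_i\Gamma\xi_i$, as in Lemma~\ref{l:comp}(4). Since $\xi$ is null,
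\[0<\la go,\xi\ra^2\le\phi_q(g)\le2\la go,\xi\ra^2 .\]
So Lemma~\ref{l:drift} applies with $K=X$ and $N=l+1$, and gives some $\epsilon_1$. Compute $r$ such that $\HH[r]$ contains every $x\in D$ with $\la x,\xi_i\ra^2\ge\epsilon_1/2$ for all $i$. The image $K$ of $G[r]$ in $X$ contains $\{\Phi_{\mathcal Q}\ge\epsilon_1\}$. Hence $\mu(X\setminus K)\le\delta/12$.

Next, for a subspace $Q$, let $q_Q(x)$ be the squared length of the component of $x$ orthogonal to the span of $Q$. Then $\phi_{q_Q}(g)\ge\sinh^2d(go,Q)$, and $\phi_{q_Q}(g)=0$ if and only if $gP_0\subseteq Q$. Let $\mathcal Q$ consist of the forms $q_Q$ for all translates $Q$ of members of $L$. By Lemma~\ref{l:comp}(3), $\{\Phi_{\mathcal Q}=0\}=Y_L$.

If $g\in G[r]$ and $\phi_{q_Q}(g)<1$, then $Q$ meets $\HH[3r]$. List the translates $Q_1,\dots,Q_m$ that meet $\HH[3r]$. Lemma~\ref{l:drift}, with this $K$ and $N=m+1$, gives $\epsilon_2$ such that $\mu\{\Phi_{\mathcal Q}<\epsilon_2\}\le\delta/2$. Put
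\[C(L,\delta)=\{g\in G[r]:\phi_{q_{Q_i}}(g)\ge\epsilon_2\text{ for all }i\le m\}.\]
Its image is $K\cap\{\Phi_{\mathcal Q}\ge\epsilon_2\}$, which has both properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: a $\Pi^0_1$ class of measures}\label{s:main}

\subsection{Twisted places}
Let $F$ be the number field generated by the entries of the generators. By a \emph{place} we mean an embedding $F\to\CC$ or a prime of $F$. Let $\kk_v$ be $\CC$ in the first case and the completion in the second. The induced homomorphism $\rho_v\colon\Gamma\to\bH(\kk_v)$ has Zariski dense image, by Borel's density theorem.

Call $v$ \emph{twisted} if \eqref{e:ext} fails for $\rho_v$. Let $\Sigma$ be the finite set consisting of all embeddings and of the primes at which some entry of a generator is not integral. At the remaining primes $\Gamma$ is bounded.

\begin{lemma}\label{l:arith}
If $\Gamma$ is bounded at every twisted place, then $\Gamma$ is arithmetic. The hypothesis is a $\Sigma^0_1$ property of the generators.
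\end{lemma}

\begin{proof}
The first assertion is the usual arithmeticity criterion. Let $\ell\subseteq F$ be generated by the traces of $\Ad\Gamma$. These traces are algebraic integers, because all primes are twisted. By Vinberg's theorem \cite{Vi}, $\Gamma$ lies in the group of integral points of an $\ell$-form of $\bH$. Each embedding of $\ell$ other than the identity extends to a twisted embedding of $F$. So the form is compact at all these embeddings, and $\Gamma$ is arithmetic.

It is decidable whether an embedding is twisted, and whether $\Gamma$ preserves a positive definite Hermitian form at that embedding. At a prime in $\Sigma$, consider the modules over the valuation ring spanned by the products of at most $j$ generators and their inverses. The group is bounded if and only if two consecutive modules coincide.
\end{proof}

\subsection{A computably compact bundle}
Put
\[Z=\prod_{v\in\Sigma}\PP(V_{\kk_v}),\qquad B=\Gamma\bs(G\times Z).\]
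With the usual archimedean and $p$-adic metrics, $Z$ is computably compact and $\Gamma$ acts on it computably. Let $B^*=B\cup\{\infty\}$ be the $1$-point compactification, with $W$ fixing $\infty$. Let $\pi\colon G\times Z\to B^*$ be the natural map.

\begin{lemma}\label{l:bundle}
The space $B^*$ has a computably compact presentation in which $\pi$ and the elements of $W(\QQ)$ are uniformly computable maps.
\end{lemma}

\begin{proof}
Give $G\times Z$ the product metric, using the operator norm on $G$. Let $f_0,f_1,\dots$ list the functions $\max(0,s-d(\cdot,p))$, for $p$ special and $s>0$ rational, together with their right translates by $W(\QQ)$. For each $i$ we can compute $r$ such that $f_i$ vanishes outside $G[r]\times Z$. Put
\[\hat f_i(\pi(g,z))=\sum_{\gamma\in\Gamma}f_i(\gamma g,\gamma z),\qquad\hat f_i(\infty)=0.\]
For $g\in G[r']$, only the elements $\gamma\in G[rr']$ contribute. So $\hat f_i\circ\pi$ is computable by Lemma~\ref{l:comp}(1). The functions $\hat f_i$ are continuous and separate the points of $B^*$. Hence
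\[d(x,y)=\sum_i2^{-i}\min\{1,|\hat f_i(x)-\hat f_i(y)|\}\]
is a compatible metric. Take as special points $\infty$ and the images of the special points of $G\times Z$. Then the metric and $\pi$ are computable. So are the elements of $W(\QQ)$, because they permute the functions $\hat f_i$.

Given $j$, choose $r$ that works for $f_0,\dots,f_j$. Every point outside the computably compact set $\pi(G[r]\times Z)$ is within $2^{-j}$ of $\infty$. This yields the required finite covers.
\end{proof}

\subsection{The classes $\mathcal C_s$}
Let $L_s$ be the finite set of $\Gamma$-subspaces enumerated by stage $s$ in Lemma~\ref{l:comp}(2). Let $\mathcal C_s$ be the set of $W$-invariant $\nu\in\Prob(B^*)$ such that
\[\nu\big(\pi(C(L_i,2^{-j})\times Z)\big)\ge1-2^{-j}\qquad\text{for all }i\le s\text{ and }j\ge1.\]
Since $W(\QQ)$ is dense in $W$, Fact~\ref{f:cc} and Lemma~\ref{l:bundle} show that the classes $\mathcal C_0\supseteq\mathcal C_1\supseteq\cdots$ are uniformly $\Pi^0_1$ in the computably compact space $\Prob(B^*)$.

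\begin{claim}\label{c:sound}
If $\mathcal C_s=\emptyset$, then every $\Gamma$-subspace lies in a translate of a member of $L_s$.
\end{claim}

\begin{proof}
Suppose that $Q$ is a counterexample. The traceless part of the orthogonal projection onto the span of $Q$ is a non-zero vector of $V_\RR$ fixed by $\Gamma_Q$. Being fixed by $\Gamma_Q$ is a system of linear equations over $F$, so there is also a non-zero fixed vector in $V_F$. It defines a point $z_Q\in Z$ fixed by $\Gamma_Q$.

Write $Q=g_0Q_0$ with $Q_0\supseteq P_0$. The stabiliser $G_0$ of $Q_0$ in $G$ contains $W$, and it acts transitively on $Q_0$ with compact stabilisers. So $\Gamma_Q\bs g_0G_0$ carries a $G_0$-invariant probability measure. Let $\nu$ be its image under the $W$-equivariant map $\Gamma_Qg\mapsto\pi(g,z_Q)$.

Each translate of a member of $L_s$ meets $Q$ in a set of volume zero in $Q$. Hence the projection of $\nu$ to $X$ vanishes on $Y_{L_s}$. By Proposition~\ref{p:tight}, $\nu\in\mathcal C_s$.
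\end{proof}

\begin{claim}\label{c:halt}
If $\Gamma$ is unbounded at some twisted place $v$, then $\mathcal C_s=\emptyset$ for some $s$.
\end{claim}

\begin{proof}
Otherwise, compactness gives some $\nu\in\bigcap_s\mathcal C_s$. Then $\nu(\{\infty\})=0$, and the projection of $\nu$ to $X$ vanishes on every $Y_Q$. By Fact~\ref{f:ratner}, $\nu$ is a lift with fibre $Z$. Since $v\in\Sigma$, we obtain a lift with fibre $\PP(V_{\kk_v})$. Theorem~\ref{t:BFMS} now gives \eqref{e:ext} for $\rho_v$, contrary to the choice of $v$.
\end{proof}

\subsection{Finalizing the proof of Theorem~\ref{thm:main}}
Search for an $s$ with $\mathcal C_s=\emptyset$, using Fact~\ref{f:cc}(1). If $\Gamma$ is non-arithmetic, the search succeeds by Lemma~\ref{l:arith} and Claim~\ref{c:halt}. By Claim~\ref{c:sound}, the maximal $\Gamma$-subspaces are the translates of those members of $L_s$ that are not properly contained in a translate of a member of $L_s$.

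We can decide whether $Q$ is contained in, or equal to, a translate of $Q'$: choose $r$ such that $Q$ meets $\HH[r]$, and apply Lemma~\ref{l:comp}(3) to $Q'$. So we can discard the non-maximal members and the repetitions. \qed

\medskip
Note that the algorithm halts whenever $\Gamma$ is unbounded at a twisted place, and that its output is correct whenever it halts.

\section{Proof of Theorem~\ref{thm:three}: geodesic surfaces in $3$-manifolds}

From the triangulation, read off a presentation of $\pi_1(M)$. By Fact~\ref{f:poin} we can enumerate the lattices in $G$ with algebraic entries, together with presentations. Isomorphism of finitely presented groups is c.e., so we eventually find such a lattice $\Gamma\cong\pi_1(M)$. By Mostow--Prasad rigidity, $M$ is isometric to $\Gamma\bs\HH^3$.

Now view $\Gamma$ as a Kleinian group. One can compute its invariant trace field $E$, its invariant quaternion algebra and the ramification of that algebra, and one can decide whether $\Gamma$ is arithmetic; see \cite{CGHN} and \cite[Theorem~8.3.2]{MR}. If it is not, apply Theorem~\ref{thm:main}. In dimension three every geodesic surface is maximal.

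Suppose that $\Gamma$ is arithmetic. By \cite[Section~9.5]{MR}, there is a geodesic surface if and only if $[E:E\cap\RR]=2$ and the ramified finite primes can be grouped into pairs of distinct primes lying over the same prime of $E\cap\RR$. This condition is decidable. If there is one surface then there are infinitely many, because the commensurator of $\Gamma$ is dense in $G$. So the answer in the arithmetic case is $0$ or $\infty$, and we can tell which. \qed

\section{Proof of Theorem~\ref{thm:vol}(1): covering the Chabauty space}

We make Wang's finiteness argument \cite{Wa} effective by means of Theorem~\ref{t:MN}. Fix $n\ge4$. By the Kazhdan--Margulis theorem \cite{KM}, there is a rational $\eta>0$ such that each lattice in $G$ has a conjugate that meets $O=\{g:\|g-I\|<\eta\}$ only in the identity. Let $\mathcal L_b\subseteq\mathcal S(G)$ consist of the lattices $\Lambda$ with $\Lambda\cap O=\{1\}$ and covolume at most $b$.

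\begin{lemma}
The sets $\mathcal L_b$ are uniformly $\Pi^0_1$ in $\mathcal K(G^*)$.
\end{lemma}

\begin{proof}
Meeting $O\setminus\{1\}$ is a c.e.\ open condition. Suppose that $\Lambda\cap O=\{1\}$. The covolume of $\Lambda$ exceeds $b$ if and only if some compact set $C$ of Haar measure greater than $b$ injects into $\Lambda\bs G$. The latter means that $\Lambda$ misses $CC^{-1}\setminus O$.

If such a $C$ exists, then a small neighbourhood of it also injects. So we may take $C$ to be a finite union of closed basic balls whose interiors already have measure greater than $b$. Haar measure has a computable density, so these sets $C$ can be enumerated. Thus having covolume greater than $b$ is also a c.e.\ open condition.
\end{proof}

A \emph{rigidity witness} consists of a tuple $\bar s$ of matrices with algebraic entries that generates a lattice $\Delta$, finitely many words that are trivial on $\bar s$, and a rational $\delta>0$. We require the following of every tuple $\bar t$ in $G$ within distance $\delta$ of $\bar s$:
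\begin{enumerate}
\item[(a)] the values of the words on $\bar t$ lie in $O$;
\item[(b)] if these values are all trivial, then $\bar t$ is conjugate to $\bar s$.
\end{enumerate}
Conditions (a) and (b) are decidable, so the witnesses are c.e. To a witness we attach the c.e.\ open set of closed subgroups that meet the open $\delta$-ball around each $s_i$. By (a) and (b), every $\Lambda\in\mathcal L_b$ in this set contains a conjugate of $\Delta$.

\begin{lemma}
These open sets cover $\mathcal L_b$.
\end{lemma}

\begin{proof}
Take a finite presentation of $\Lambda\in\mathcal L_b$, with generating tuple $\bar t$. Lattices in $G$ are locally rigid because $n\ge4$ \cite{We,GR}. So (a) and (b) hold for $\bar t$, the relators, and some rational $2\delta$. Algebraic points are dense in the real variety defined by the relators; choose one, $\bar s$, at distance less than $\delta$ from $\bar t$. It is conjugate to $\bar t$. With the relators and $\delta$ it forms a witness whose open set contains $\Lambda$.
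\end{proof}

By Fact~\ref{f:cc}(1) we can compute lattices $\Delta_1,\dots,\Delta_u$ such that each lattice of covolume at most $b$ contains a conjugate of one of them. For each $\Delta_i$, run the test of Lemma~\ref{l:arith} and the algorithm of Section~\ref{s:main} in parallel. At least one of them halts. If the test halts first, then $\Delta_i$ is arithmetic and we discard it.

Otherwise we obtain the maximal $\Delta_i$-subspaces $Q$, up to translation. We also obtain upper bounds for their covolumes: $D_Q$ is covered by the simplices spanned by its vertices, and a hyperbolic simplex of dimension at least two has volume at most $\pi$. Let $f_n(b)$ exceed all these bounds and the lengths of all these lists.

A non-arithmetic $\Lambda$ of covolume at most $b$ contains, up to conjugacy, some $\Delta_i$ that was not discarded. The index is finite, so $\Lambda$-subspaces and $\Delta_i$-subspaces are the same. Passing from $\Delta_i$ to $\Lambda$ increases neither the number of orbits nor the covolumes. \qed

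\section{Proof of Theorem~\ref{thm:vol}(2): Dehn fillings}

Each geodesic surface has area at least $2\pi$, so it suffices to bound the total area. Suppose that $M_k=\Gamma_k\bs\HH^3$ are non-arithmetic manifolds of volume at most $b$, and that the total area $A_k$ of their geodesic surfaces tends to infinity. Each $A_k$ is finite, so we may assume that the $M_k$ are pairwise non-isometric. We pass to subsequences freely.

By the J{\o}rgensen--Thurston theorem \cite[Chapter~E]{BP}, we may assume that the $\Gamma_k$ converge in the Chabauty topology to a torsion-free non-uniform lattice $\Gamma$. Moreover, there are surjections $\rho_k\colon\Gamma\to\Gamma_k$ that converge to the inclusion $\rho_\infty$. Identify $G$ with $\mathrm{PSL}_2(\CC)$, and lift the $\rho_k$ and $\rho_\infty$ to $\SL_2(\CC)$, preserving the convergence. We identify $\RR^4$ with the Hermitian tensors in $\CC^2\otimes\CC^2$, on which $g$ acts as $g\otimes\bar g$. Then $\bH(\CC)=\PGL_2(\CC)^2$.

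\medskip
\noindent\emph{A brief discussion.} The surfaces in the $M_k$ equidistribute in $\Gamma\bs\HH^3$, so they produce a lift for each limit of Galois conjugates of the $\rho_k$. The difficulty is to find a limit that is unbounded and Zariski dense, but does not extend to $G$. Heights provide one. However, it may be defined over a non-archimedean field that is not locally compact, where Theorem~\ref{t:BFMS} does not apply.

\subsection{Equidistribution}
Let $\mathcal P$ be the manifold of planes in $\HH^3$, and let $\mathcal P_k\subseteq\mathcal P$ be the set of $\Gamma_k$-subspaces.

Choose $\epsilon$ so small that $o$ is $\epsilon$-thick for $\Gamma$ and all $\Gamma_k$, and that the components of the $\epsilon$-thin part of $\HH^3$ have disjoint $1$-neighbourhoods. These components are horoballs and tubes, so none of them contains a plane. The thick parts of the quotients are connected and of bounded volume. Hence they lie within a fixed distance $d$ of the image of $o$.

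Let $\mathcal D\subseteq\mathcal P$ be the compact set of planes within distance $d+1$ of $o$. For $\Gamma$ and for each $\Gamma_k$, every plane has a translate in the interior of $\mathcal D$. Put
\[N_k=|\mathcal P_k\cap\mathcal D|,\qquad m_k=\frac1{N_k}\sum_{P\in\mathcal P_k}\delta_P .\]

\begin{lemma}\label{l:equi}
A subsequence of $(m_k)$ converges vaguely to a non-zero $G$-invariant measure on $\mathcal P$.
\end{lemma}

\begin{proof}
Each component of the intersection of a geodesic surface with the thin part of $M_k$ is a convex subset of $\HH^2$ modulo an elementary group. Its area is at most the length of its boundary, and hence at most the area of the collar of width $1$ around it. These collars are disjoint and thick. So at least half of the area is thick, and $A_k=O(N_k)$. In particular $N_k\to\infty$.

Every compact subset of $\mathcal P$ is covered by finitely many $\Gamma$-translates of the interior of $\mathcal D$. For large $k$ it is covered by the corresponding $\Gamma_k$-translates. So a subsequence of $(m_k)$ converges to a $\Gamma$-invariant Radon measure $m$ with $m(\mathcal D)\ge1$.

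The measure $m_k$ corresponds to a $W$-invariant measure on $\Gamma_k\bs G$ of total mass $O(A_k/N_k)=O(1)$. A compact set that injects into $\Gamma\bs G$ has a neighbourhood that injects into $\Gamma_k\bs G$ for large $k$. So $m$ corresponds to a finite $W$-invariant measure on $X$. By Fact~\ref{f:ratner}, it remains to show that $m(\{P\})=0$ for each $\Gamma$-subspace $P$.

Suppose that $m(\{P\})=c>0$. Work in a chart around $P$. Choose balls $O_k$ shrinking to $P$ with $m_k(O_k)\to c$, and let $m_k'$ be the restriction of $m_k$ to $O_k$. For $\gamma\in\Gamma_P$, the sets $\rho_k(\gamma)O_k$ also shrink to $P$ and have $m_k$-measure tending to $c$. Hence $\rho_k(\gamma)m_k'-m_k'\to0$ in total variation.

The diagonal has $m'_k\times m'_k$-measure $O(1/N_k)$. Push the rest of $m'_k\times m'_k$ forward by $(x,y)\mapsto[x-y]$, and take a limit. Since $\rho_k(\gamma)\to\gamma$ in the $C^1$ topology, the limit is a $\Gamma_P$-invariant measure of mass $c^2$ on $\PP(T_P\mathcal P)$. Up to sign, $\Gamma_P$ acts on $T_P\mathcal P$ as a lattice in $\mathrm O(2,1)$ acts on $\RR^3$. This action is unbounded and strongly irreducible, so by Furstenberg's lemma there is no such measure.
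\end{proof}

\begin{lemma}\label{l:lift}
Let $\Gamma$ act continuously on a compact metric space $Z$. Let $\alpha_k$ be further actions such that $\alpha_k(\gamma)\to\gamma$ uniformly for each $\gamma$. Let $z_k\colon\mathcal P_k\to Z$ satisfy $z_k(\rho_k(\gamma)P)=\alpha_k(\gamma)z_k(P)$. Then there is a lift whose fibre is the set of limit points of sequences $z_k(P_k)$ with $P_k\in\mathcal P_k$.
\end{lemma}

\begin{proof}
Take a vague limit of the measures $N_k^{-1}\sum_P\delta_{(P,z_k(P))}$ on $\mathcal P\times Z$. It is $\Gamma$-invariant, and it projects to the measure of Lemma~\ref{l:equi}. Disintegrate it, and compose with $g\mapsto gP_0$.
\end{proof}

\subsection{Choosing a place}
Fix two loxodromic elements of $\Gamma$ without a common fixed point. After conjugation, each $\rho_k$ and $\rho_\infty$ sends the first to an upper triangular matrix with upper right entry $1$, and the second to a lower triangular matrix. This preserves the convergence, and a character determines only finitely many representations in this normal form.

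Fix a basis of each of the $c$ cusp subgroups. Let $\mathcal R$ be the variety, defined over $\ZZ$, of pairs $(\rho,\lambda)$ as follows: $\rho\colon\Gamma\to\SL_2$ is in normal form, and $\lambda\in\mathbb G_m^{2c}$ lists one eigenvalue of each basis element. We get distinct points $x_k=(\rho_k,\lambda_k)$ of $\mathcal R$ converging to a point $x_\infty=(\rho_\infty,\lambda_\infty)$. They are algebraic, because lattices have algebraic traces.

We use two facts from the theory of hyperbolic Dehn surgery \cite{NZ}, \cite[Appendix~B]{BoP}.
\begin{enumerate}
\item[(i)] The point $x_\infty$ is isolated in its fibre under $(\rho,\lambda)\mapsto\lambda$.
\item[(ii)] For $(\rho,\lambda)$ near $x_\infty$, the two coordinates $u,u'$ of $\log(\lambda/\lambda_\infty)$ that belong to a cusp satisfy $u'=\pm\tau u$, with $\tau$ close to the non-real shape of that cusp.
\end{enumerate}
Write $\hgt$ for the absolute logarithmic Weil height.

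\begin{lemma}\label{l:height}
Along a subsequence, $1+\hgt(x_k)=O(\hgt(\lambda_k))$.
\end{lemma}

\begin{proof}
Let $\mathcal Z\subseteq\mathcal R$ be a minimal closed subvariety over $\overline\QQ$ that contains infinitely many $x_k$, and keep only these. Then $\mathcal Z$ is irreducible, has positive dimension, and contains $x_\infty$. Each proper subvariety contains only finitely many $x_k$.

Let $\mathcal T$ be the closure of the image of $\mathcal Z$ in $\mathbb G_m^{2c}$. By (i), $\dim\mathcal T=\dim\mathcal Z$. So each coordinate function on $\mathcal Z$ satisfies a polynomial equation over $\overline\QQ[\mathcal T]$ whose leading coefficient is non-zero at almost all $x_k$. Hence $\hgt(x_k)=O(1+\hgt(\lambda_k))$.

Suppose that $\mathcal T$ is a coset of a subtorus. Then it is smooth, so by (i) the map $\mathcal Z\to\mathcal T$ is open at $x_\infty$. The image of any neighbourhood of $x_\infty$ therefore contains $\lambda_\infty\exp(sw)$ for some non-zero $w\in\ZZ^{2c}$ and all small $s$. This contradicts (ii).

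By Zhang's theorem \cite{Zh}, on an irreducible subvariety of a torus that is not a torsion coset, the points of sufficiently small height are not Zariski dense. So $\hgt(\lambda_k)$ is eventually bounded away from zero.
\end{proof}

Let $R$ be the coordinate ring of $\mathcal R\times\mathcal R$ over $\ZZ$. It comes with two representations $\rho^1,\rho^2\colon\Gamma\to\SL_2(R)$. The pair of complex conjugate points $(x_k,\bar x_k)$ defines a homomorphism $y_k\colon R\to\overline\QQ$.

There is $\delta\in R$, non-zero at $(x_\infty,\bar x_\infty)$, whose non-vanishing over a field of characteristic zero implies that $(\rho^1,\rho^2)$ is Zariski dense. To get it, take a determinant expressing that $\Ad\rho^1\oplus\Ad\rho^2$ spans $M_3\times M_3$. Multiply it by suitable entries of $\rho^1(\gamma)^{120}-I$ and $\rho^2(\gamma)^{120}-I$, for a loxodromic $\gamma$. The determinant makes the Lie algebra of the Zariski closure an ideal. The other factors exclude finite projections. We may assume that $y_k(\delta)\ne0$ for all $k$.

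We next compare heights place by place, as in Breuillard's proof of the height gap theorem \cite{Br}. Let $v$ be a place of a number field containing $y_k(R)$, with $|\cdot|_v$ extending a standard absolute value of $\QQ$. Put $\beta_v=1$ if $v$ is archimedean, and $\beta_v=p^{-2}$ if $v$ divides $p$. Define
\[e_v=\log\max\{1,|\lambda_k|_v\},\qquad s_v=\beta_v+\log\max\{1,|x_k|_v,|\bar x_k|_v,|y_k(\delta)|_v^{-1}\},\]
where the absolute value of a tuple is the maximum over its coordinates.

With the usual weights, the $e_v$ sum to $\hgt(\lambda_k)$ and the $s_v$ sum to $O(1+\hgt(x_k))$. By Lemma~\ref{l:height}, there are a constant $C$ and places $v_k$ such that
\begin{equation}\label{e:place}
0<s_{v_k}\le Ce_{v_k}.
\end{equation}
Extend $v_k$ to $\overline\QQ$. We may assume that the same coordinate $\lambda^\circ\in R$ realises $e_{v_k}$ for all $k$. It is an eigenvalue of $\rho^1(\gamma^\circ)$ for a parabolic $\gamma^\circ\in\Gamma$.

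Each $P\in\mathcal P_k$ has a normal vector $n_P\in\overline\QQ{}^2\otimes\overline\QQ{}^2$, unique up to a scalar. Up to a scalar,
\begin{equation}\label{e:normal}
n_{\rho_k(\gamma)P}=y_k\big(\rho^1(\gamma)\otimes\rho^2(\gamma)\big)\,n_P .
\end{equation}

\subsection{The archimedean case}
Suppose that the $v_k$ are archimedean and that the $s_{v_k}$ are bounded. Let $\sigma_k\colon\overline\QQ\to\CC$ induce $v_k$. A subsequence of the $\sigma_k\circ y_k$ converges to a homomorphism $y\colon R\to\CC$ with $y(\delta)\ne0$. By \eqref{e:place}, $|y(\lambda^\circ)|>1$. So $y$ defines an unbounded, Zariski dense representation $\rho\colon\Gamma\to\bH(\CC)$.

By \eqref{e:normal}, Lemma~\ref{l:lift} applies to $z_k(P)=[\sigma_k(n_P)]$. It gives a lift with fibre $\PP(\CC^4)$. This space maps equivariantly to $\PP(V_\CC)$, by sending $[u]$ to the traceless part of $\la\cdot,u\ra u$. So Theorem~\ref{t:BFMS} yields \eqref{e:ext}. But $\Ad\gamma^\circ$ is unipotent and $\Ad\rho(\gamma^\circ)$ is not, a contradiction.

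\subsection{The non-archimedean case}
Otherwise we may assume that the $v_k$ are all non-archimedean, or that $s_{v_k}\to\infty$. Put $|\cdot|_k=|\cdot|_{v_k}^{1/s_{v_k}}$. These are absolute values, and $|y_k(r)|_k$ is bounded for each $r\in R$. Along a subsequence, $|r|=\lim_k|y_k(r)|_k$ exists for all $r$. It is an ultrametric multiplicative seminorm on $R$.

Let $\KK$ be the completed fraction field of $R$ modulo the kernel of this seminorm. It is a separable complete valued field. We have $|\delta|\ge e^{-1}$ and $|\lambda^\circ|\ge e^{1/C}$. The choice of $\beta_v$ gives $|p|\ge p^{-p^2}$ for each prime $p$, so $\KK$ has characteristic zero. Thus $(\rho^1,\rho^2)$ is Zariski dense in $H=\PGL_2(\KK)^2$.

\begin{lemma}\label{l:semi}
There is a lift whose fibre is the space of non-zero ultrametric seminorms on $\KK^2\otimes\KK^2$, up to scaling.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_4$ be the standard basis of $R^4=R^2\otimes R^2$, and let $\la\,,\ra$ be the invariant bilinear form. Put $c_r=\max\{1,\sup_k|y_k(r)|_k\}$. Let $Z$ consist of the subadditive functions $z\colon R^4\to[0,\infty)$ with $z(rx)\le c_rz(x)$ and $\max_iz(b_i)=1$. It is compact and metrizable in the product topology. The group $\Gamma$ acts on it continuously, by precomposition followed by normalisation. Put
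\[z_k(P)(x)=|\la y_k(x),n_P\ra|_k\big/\max_i|\la b_i,n_P\ra|_k .\]
By \eqref{e:normal}, Lemma~\ref{l:lift} applies, with all $\alpha_k$ equal to the given action. Each limit point $z$ is ultrametric and satisfies $z(rx)=|r|z(x)$. So it induces a seminorm on $\KK^4$.
\end{proof}

For a finite-dimensional $\KK$-space $E$, let $\mathcal N(E)$ be the space of ultrametric norms on $E$ up to scaling, with the metric $\log\sup(z/z')+\log\sup(z'/z)$. It is separable, because norms that are diagonal in some basis are dense. Since $|\lambda^\circ|>1$, the element $\gamma^\circ$ has unbounded orbits in $\mathcal N(\KK^2)$, acting through $\rho^1$, and in $\mathcal N(\KK^2\otimes\KK^2)$.

Let $U\cong\RR^2$ be the horospherical subgroup of $G$ contracted by conjugation with $a_t$. Together with $W$ it generates $G$.

\begin{claim}\label{c:metric}
There is no lift with fibre $\mathcal N(\KK^2)$ or $\mathcal N(\KK^2\otimes\KK^2)$.
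\end{claim}

\begin{proof}
This is Mautner's argument. Given a lift $(\nu_g)$, let $\psi(h)$ be the mean over $X$ of the Prokhorov distance between $\nu_g$ and $\nu_{gh}$. The function $\psi$ is subadditive, continuous at $1$, and zero on $W$. For $u\in U$ we get $\psi(u)=\psi(a_t^{-1}ua_t)\to0$. So $\psi$ vanishes on $G$, and $\nu_g$ is a constant $\Gamma$-invariant measure. A ball of measure greater than $1/2$ meets all its translates. So the orbits are bounded, a contradiction.
\end{proof}

We will use that the orbits of $H$ on the $\KK$-points of an $H$-variety are locally closed and homeomorphic to the corresponding coset spaces \cite[Section~2]{BDL}. In particular, an orbit-valued invariant of an ergodic action is almost everywhere constant. The next claim adapts the method of algebraic representations of Bader and Furman \cite{BF}, as used in \cite{BFMS}.

\begin{claim}\label{c:gate}
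Let $Y$ be the set of $\KK$-points of an $H$-variety. A measurable map $\varphi\colon G\to Y$ with $\varphi(\gamma gw)=\gamma\varphi(g)$ is almost everywhere constant.
\end{claim}

\begin{proof}
For $u_1,\dots,u_r\in U$, put $\Psi(g)=(\varphi(gu_1),\dots,\varphi(gu_r))$. This map is $\Gamma$-equivariant. Since $U$ is abelian, it is right invariant under $U\cap W$, which acts ergodically on $X$ by Moore's theorem. So its values lie almost everywhere in one orbit $H\Psi_0$. Choose the $u_i$ so that the algebraic stabiliser of $\Psi_0$ has least dimension, and then fewest components.

Adding another $u\in U$ to the tuple does not shrink the stabiliser. So there is $y(u)\in Y$ such that, for almost all $g$,
\[\Psi(g)=h\Psi_0\ \Longrightarrow\ \varphi(gu)=h\,y(u).\]
If $u_j\to u$, then a subsequence of $\varphi(gu_j)$ converges to $\varphi(gu)$ almost everywhere. Hence $y$ is continuous. As $U$ is connected and $Y$ is totally disconnected, $y$ is constant. So $\varphi$ is invariant under $U$ as well as $W$, and hence under $G$.
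\end{proof}

\subsection{Finalizing the proof of Theorem~\ref{thm:vol}(2)}
Let $(\nu_g)$ be the lift from Lemma~\ref{l:semi}. The kernel of a seminorm is a proper subspace of $\KK^2\otimes\KK^2$. The kernel and the induced norm on the quotient are Borel functions of the seminorm.

Let $\mathfrak f(g)\subseteq\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ consist of the elements that preserve the kernel of $\nu_g$-almost every seminorm. By Claim~\ref{c:gate}, applied to a Grassmannian, $\mathfrak f(g)=\mathfrak f$ is constant. It is $\Gamma$-invariant, so it is an ideal.

\smallskip
\noindent\emph{Case 1: $\mathfrak f\supseteq\mathfrak{sl}_2\oplus0$.} Almost every kernel has the form $\KK^2\otimes E$, where $E$ is zero or a line. If $E=0$, the seminorm is a point of $\mathcal N(\KK^2\otimes\KK^2)$. If $E$ is a line, the quotient norm on $\KK^2\otimes(\KK^2/E)$ defines a point of $\mathcal N(\KK^2)$, equivariantly. Condition on an alternative that has positive probability. By ergodicity of $W$ on $X$, the result is still a lift. This contradicts Claim~\ref{c:metric}.

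\smallskip
\noindent\emph{Case 2: $\mathfrak f\subseteq0\oplus\mathfrak{sl}_2$.} Draw kernels independently according to $\nu_g$. The Lie algebra of their joint stabiliser decreases, and almost surely reaches $\mathfrak f$ after finitely many steps. Choose $r$ such that $r$ steps suffice with positive probability. Condition on this event, and pass to a $W$-ergodic component.

We obtain a lift whose fibre is a single orbit $H/S$, where $S$ has Lie algebra $\mathfrak f$. The projection of $S$ to the first factor of $H$ is finite, so it fixes a point of $\mathcal N(\KK^2)$. This gives an equivariant map $H/S\to\mathcal N(\KK^2)$, again contradicting Claim~\ref{c:metric}. \qed

\medskip
This argument does not produce an algorithm, and we leave open whether $f_3$ can be chosen computable. It would also be interesting to have explicit bounds in Theorem~\ref{thm:vol}(1).

\appendix

\section{Proof of Fact~\ref{f:ratner}}\label{A}

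There are countably many $\Gamma$-subspaces, so by ergodic decomposition we may assume that the measure is ergodic. By Ratner's theorem it is then the invariant measure on a closed orbit $\Gamma gS$. Here $S\supseteq W$ is a closed connected subgroup, and $\Gamma\cap gSg^{-1}$ is a lattice in $gSg^{-1}$.

As a $W$-module,
\[\mathfrak{so}(n,1)=\mathfrak{so}(2,1)\oplus(\RR^3\otimes\RR^{n-2})\oplus\mathfrak{so}(n-2).\]
The Lie algebra of $S$ contains the first summand, and the other two summands are isotypic of different types. So it equals $\mathfrak{so}(2,1)\oplus(\RR^3\otimes E)\oplus\mathfrak c$, where $E\subseteq\RR^{n-2}$ and $\mathfrak c\subseteq\mathfrak{so}(n-2)$ preserves $E$. Thus $S$ preserves the subspace $Q_0$ of $\HH^n$ spanned by $\RR^3\oplus E$, and acts transitively on it.

If $E=\RR^{n-2}$, then $S=G$ and the measure is the Haar measure. Otherwise $gQ_0$ is a $\Gamma$-subspace and the orbit lies in $Y_{gQ_0}$, contrary to the hypothesis.

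\section{Proof of Lemma~\ref{l:comp}(4)}\label{B}

Call $a\in G$ \emph{small at $go$} if $\|g^{-1}ag-I\|<1/8$. This depends only on the point $go$. For each ideal vertex of $D$, find a non-trivial unipotent $a\in\Gamma$ that fixes it. This element is small throughout a sufficiently deep horoball at the vertex. So we can find a null vector $\xi$ representing the vertex such that $a$ is small on $\{x:\la x,\xi\ra^2<1\}$.

Suppose that this horoball meets its translate by $\gamma\in\Gamma$. After conjugating, both $a$ and $b_0=\gamma a\gamma^{-1}$ are within $1/8$ of $I$. Put $b_{j+1}=b_jab_j^{-1}$. Then
\[b_{j+1}-a=\big((b_j-a)(a-I)-(a-I)(b_j-a)\big)\,b_j^{-1}.\]
By induction, $\|b_j^{-1}\|\le2$ and $\|b_j-a\|\le2^{-j-2}$. Since $\Gamma$ is discrete, $b_j=a$ for some $j$.

Each $b_j$ is parabolic, with a unique fixed point at infinity, and the fixed point of $b_{j+1}$ is $b_j[\xi]$. So if $b_{j+1}$ fixes $[\xi]$, then so does $b_j$. By downward induction $b_0$ fixes $[\xi]$, which means that $\gamma[\xi]=[\xi]$. In a discrete group a loxodromic element cannot share a fixed point with a parabolic one. Hence $\gamma\xi=\xi$.

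\begin{thebibliography}{BFMS21}

\bibitem[BDL17]{BDL} U.~Bader, B.~Duchesne, and J.~L\'ecureux. Almost algebraic actions of algebraic groups and applications to algebraic representations. \emph{Groups Geom. Dyn.}, 11:705--738, 2017.

\bibitem[BF20]{BF} U.~Bader and A.~Furman. Super-rigidity and non-linearity for lattices in products. \emph{Compos. Math.}, 156:158--178, 2020.

\bibitem[BFMS21]{BFMS} U.~Bader, D.~Fisher, N.~Miller, and M.~Stover. Arithmeticity, superrigidity, and totally geodesic submanifolds. \emph{Ann. of Math.}, 193:837--861, 2021.

\bibitem[BLM24]{BLM} B.~Basilio, C.~Lee, and J.~Malionek. Totally geodesic surfaces in hyperbolic 3-manifolds: algorithms and examples. In \emph{40th International Symposium on Computational Geometry}, 2024.

\bibitem[BoP01]{BoP} M.~Boileau and J.~Porti. \emph{Geometrization of 3-orbifolds of cyclic type}. Ast\'erisque 272, 2001.

\bibitem[BP92]{BP} R.~Benedetti and C.~Petronio. \emph{Lectures on hyperbolic geometry}. Springer, 1992.

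\bibitem[Bre11]{Br} E.~Breuillard. A height gap theorem for finite subsets of $\mathrm{GL}_d(\overline\QQ)$ and nonamenable subgroups. \emph{Ann. of Math.}, 174:1057--1110, 2011.

\bibitem[BU24]{BU} G.~Baldi and D.~Urbanik. Effective atypical intersections and applications to orbit closures. Preprint, 2024.

\bibitem[CGHN00]{CGHN} D.~Coulson, O.~Goodman, C.~Hodgson, and W.~Neumann. Computing arithmetic invariants of 3-manifolds. \emph{Experiment. Math.}, 9:127--152, 2000.

\bibitem[DaM93]{DaM} S.~G. Dani and G.~A. Margulis. Limit distributions of orbits of unipotent flows and values of quadratic forms. In \emph{I.~M.~Gelfand Seminar}, pages 91--137. Amer. Math. Soc., 1993.

\bibitem[DM23]{DM} R.~Downey and A.~Melnikov. Computably compact metric spaces. \emph{Bull. Symb. Log.}, 29:170--263, 2023.

\bibitem[EM04]{EM} A.~Eskin and G.~Margulis. Recurrence properties of random walks on finite volume homogeneous manifolds. In \emph{Random walks and geometry}, pages 431--444. de Gruyter, 2004.

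\bibitem[EP94]{EP} D.~Epstein and C.~Petronio. An exposition of Poincar\'e's polyhedron theorem. \emph{Enseign. Math.}, 40:113--170, 1994.

\bibitem[FLMS21]{FLMS} D.~Fisher, J.-F. Lafont, N.~Miller, and M.~Stover. Finiteness of maximal geodesic submanifolds in hyperbolic hybrids. \emph{J. Eur. Math. Soc.}, 23:3591--3623, 2021.

\bibitem[GHR11]{GHR} S.~Galatolo, M.~Hoyrup, and C.~Rojas. Dynamics and abstract computability: computing invariant measures. \emph{Discrete Contin. Dyn. Syst.}, 29:193--212, 2011.

\bibitem[GR70]{GR} H.~Garland and M.~S. Raghunathan. Fundamental domains for lattices in ($\RR$-)rank 1 semisimple Lie groups. \emph{Ann. of Math.}, 92:279--326, 1970.

\bibitem[HR09]{HR} M.~Hoyrup and C.~Rojas. Computability of probability measures and Martin-L\"of randomness over metric spaces. \emph{Inform. and Comput.}, 207:830--847, 2009.

\bibitem[KM68]{KM} D.~Kazhdan and G.~Margulis. A proof of Selberg's hypothesis. \emph{Mat. Sb.}, 75:163--168, 1968.

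\bibitem[LM23]{LM} E.~Lindenstrauss and A.~Mohammadi. Polynomial effective density in quotients of $\HH^3$ and $\HH^2\times\HH^2$. \emph{Invent. Math.}, 231:1141--1237, 2023.

\bibitem[LP22]{LP} K.~Le and R.~Palmer. Totally geodesic surfaces in twist knot complements. \emph{Pacific J. Math.}, 319:153--179, 2022.

\bibitem[MM22]{MM} G.~Margulis and A.~Mohammadi. Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces. \emph{Ergodic Theory Dynam. Systems}, 42:1188--1219, 2022.

\bibitem[MN24]{MN} A.~G. Melnikov and A.~Nies. Computably locally compact groups and their closed subgroups. arXiv preprint, July 2024.

\bibitem[MR03]{MR} C.~Maclachlan and A.~W. Reid. \emph{The arithmetic of hyperbolic 3-manifolds}. Springer, 2003.

\bibitem[MS95]{MS} S.~Mozes and N.~Shah. On the space of ergodic invariant measures of unipotent flows. \emph{Ergodic Theory Dynam. Systems}, 15:149--159, 1995.

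\bibitem[NZ85]{NZ} W.~Neumann and D.~Zagier. Volumes of hyperbolic three-manifolds. \emph{Topology}, 24:307--332, 1985.

\bibitem[Rat06]{Rc} J.~Ratcliffe. \emph{Foundations of hyperbolic manifolds}. Springer, second edition, 2006.

\bibitem[Rat91]{Rt} M.~Ratner. On Raghunathan's measure conjecture. \emph{Ann. of Math.}, 134:545--607, 1991.

\bibitem[Ril83]{Ri} R.~Riley. Applications of a computer implementation of Poincar\'e's theorem on fundamental polyhedra. \emph{Math. Comp.}, 40:607--632, 1983.

\bibitem[Vin71]{Vi} E.~B. Vinberg. Rings of definition of dense subgroups of semisimple linear groups. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 35:45--55, 1971.

\bibitem[Wan72]{Wa} H.-C. Wang. Topics on totally discontinuous groups. In \emph{Symmetric spaces}, pages 459--487. Dekker, 1972.

\bibitem[Wei62]{We} A.~Weil. On discrete subgroups of Lie groups II. \emph{Ann. of Math.}, 75:578--602, 1962.

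\bibitem[Zha95]{Zh} S.~Zhang. Positive line bundles on arithmetic varieties. \emph{J. Amer. Math. Soc.}, 8:187--221, 1995.

\end{thebibliography}

\end{document}
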